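\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks, linkcolor=black, citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbf{D}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\HSC}{\operatorname{HSC}}
\newcommand{\tr}{\operatorname{tr}}

\title{A Curvature-Free Wu--Yau Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The curvature hypothesis in the Wu--Yau theorem is replaced by a mean value inequality for holomorphic discs that is independent of the metric. A compact K\"ahler manifold satisfying this inequality is shown to have ample canonical bundle as soon as one of its points lies on no Brody curve. This contains the theorems of Broder--Stanfield and Wan, and the K\"ahler case of Kobayashi's conjecture. When the canonical bundle is semiample, a subexponential bound on the derivative of a disc in terms of its area suffices, and the only alternative to ampleness is a fibration by torus quotients.
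\end{abstract}

\maketitle

\section{Introduction and Main Results}

A \textit{Brody curve} in a compact complex manifold $X$ is a non-constant holomorphic map $\C\to X$ with bounded derivative. The manifold is Kobayashi hyperbolic exactly when it has no such curve \cite{Brody}. Kobayashi conjectured that the canonical bundle $K_X$ is then ample. The first results in all dimensions assumed negative holomorphic sectional curvature ($\HSC$). Wu--Yau \cite{WY1} and Tosatti--Yang \cite{TY} treated K\"ahler metrics with $\HSC<0$. Broder--Stanfield \cite[Theorem 1.1]{BS} treated pluriclosed metrics with $\HSC<0$ on compact K\"ahler manifolds.

The Broder--Stanfield theorem has since been extended in two directions. Kobayashi's conjecture was proved by OpenAI \cite{OAI1} for K\"ahler manifolds (see also \cite{LSWZ}), and by Qin--Tian \cite{QT} in general. These theorems require that there be no Brody curve anywhere in $X$. Wan \cite{Wan}, extending \cite{DT,WY2}, proved ampleness for compact K\"ahler manifolds carrying a Hermitian metric with $\HSC\le0$ everywhere and $\HSC<0$ at one point. Here Brody curves may be present, but the proof depends on a Chern--Lu identity for the Hermitian metric.

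Our first theorem contains both K\"ahler statements and makes no reference to curvature. Let $\D$ be the unit disc and $\sigma$ the normalized arc length on $\T=\partial\D$. We say that $X$ satisfies the \textit{Jensen condition} if there is a constant $C_0\geq 0$ such that
\begin{equation}\tag{J}
\log^+|f'(0)|^2\ \le\ \int_\T\log^+|f'|^2\,d\sigma+C_0
\end{equation}
for every map $f$ to $X$ that is holomorphic near $\overline\D$. The norm comes from any Hermitian metric, and a change of metric only changes $C_0$. All manifolds are connected and of positive dimension.

\subsection*{Theorem 1.1}
\textit{Let $X$ be a compact K\"ahler manifold satisfying \textup{(J)}. If some point of $X$ lies on no Brody curve, then $X$ is projective and $K_X$ is ample.}\\

Condition (J) holds if $X$ is hyperbolic, and it holds if $X$ has a Hermitian or continuous Finsler metric of non-positive holomorphic curvature. It also holds for any manifold that maps to one of these with hyperbolic fibers, such as a branched cover of a torus (see Example 2.2). In Wan's setting, no Brody curve passes through the point where $\HSC<0$.

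If $K_X$ is semiample, a weaker hypothesis gives a stronger conclusion. We say that $X$ satisfies the \textit{subexponential condition} if for every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that
\begin{equation}\tag{S}
\log^+|f'(0)|^2\ \le\ \varepsilon\operatorname{Area}(f)+C_\varepsilon
\end{equation}
for every holomorphic $f:\D\to X$. This follows from (J), which even gives $|f'(0)|^2\le C(1+\operatorname{Area}(f))$.

\subsection*{Theorem 1.2}
\textit{Let $X$ be a compact K\"ahler manifold satisfying \textup{(S)}.}
\begin{itemize}
\item[(i)] \textit{If $c_1(X)=0$ in $H^2(X,\mathbf R)$, then $X$ is a finite \'etale quotient of a torus.}
\item[(ii)] \textit{If $K_X$ is semiample, then either $K_X$ is ample, or the general fiber of the Iitaka fibration is a finite \'etale quotient of a torus of positive dimension.}
\end{itemize}

\medskip

Condition (S) makes $K_X$ nef. For projective $X$, the semiampleness in (ii) is therefore supplied by the abundance theorem of the preprint \cite{OAI2}, which we do not otherwise use. Part (i) implies that every simply connected Calabi--Yau manifold contains discs $f_k$ with $|f_k'(0)|\to\infty$ and $\operatorname{Area}(f_k)=O(\log|f_k'(0)|)$. Under the much stronger assumption of a K\"ahler metric with $\HSC\le0$, finer structure theorems appear in \cite{Str1,Str2}.

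Both proofs minimize a functional on holomorphic discs and sum its second variation over a frame that is unitary on the boundary. This method is due to \cite{OAI1,LSWZ}, and it gives the volume estimates of \cite{QT,Zhang}. We add two ingredients. For Theorem 1.1, a second Monge--Amp\`ere equation forces a fixed proportion of an extremal disc into any prescribed open set. For Theorem 1.2, a logarithmic term in the functional forces an extremal disc to be asymptotically flat and totally geodesic near its boundary.

We have not been able to remove the K\"ahler assumption from Theorem 1.1. In particular, the non-K\"ahler case of the quasi-negative conjecture of Yang--Zheng \cite[Conjecture 1.1(b)]{YZ} is not settled here (see Question 5.2).

\section{The Jensen and Subexponential Conditions}

Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$, and set $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. For a real $(1,1)$--form $\alpha=\frac{\sqrt{-1}}{2\pi}\alpha_{j\bar k}dz^j\wedge d\bar z^k$, write
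$$\alpha(V,W)=\alpha_{j\bar k}V^j\overline{W^k},\qquad \alpha(V)=\alpha(V,V),\qquad |V|^2=\omega(V).$$
We identify a K\"ahler metric $g$ with its form and put $\Ric_g=-dd^c\log\det g$. A \textit{disc} is a holomorphic map $f:\D\to X$. If $\mu$ is Lebesgue measure divided by $\pi$, then $f^*\alpha=\alpha(f')\,d\mu$. We write $A_\alpha(f)=\int_\D f^*\alpha$ and $\D_r=\{|z|<r\}$.

\subsection*{Lemma 2.1}
\textit{If \textup{(J)} holds, then every disc satisfies
\begin{equation}\label{areaJ}
\log^+|f'(0)|^2\le\int_\D\log^+|f'|^2d\mu+C_0+1,\qquad |f'(0)|^2\le e^{C_0+1}(1+A_\omega(f)).
\end{equation}
In particular, \textup{(S)} holds. If \textup{(S)} holds, then discs of bounded area form a normal family and $K_X$ is nef. If in addition $c_1(K_X)^n>0$, then $K_X$ is ample.}

\begin{proof}
Applying (J) to $z\mapsto f(rz)$ gives
$$\log^+|f'(0)|^2\le\int_\T\log^+|f'(rz)|^2d\sigma+C_0+\log r^{-2}.$$
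Integration against $2r\,dr$ gives the first inequality. The second follows from $\log^+x\le\log(1+x)$ and concavity.

Assume (S). Applied to subdiscs, it bounds $|f'|$ locally in terms of the area, which gives normality. A rational curve $c$ would give discs $z\mapsto c(kz)$ violating (S), so there is none. By \cite[Theorem 1.1]{Ou} and \cite[Theorem 1.3]{CH}, a compact K\"ahler manifold without rational curves has nef canonical bundle (this reduction is also used in \cite{Tang,Wan}). If $c_1(K_X)^n>0$, then $K_X$ is big \cite{DP}. Hence $X$ is Moishezon and K\"ahler, so projective. A projective manifold of general type without rational curves has ample canonical bundle \cite[Lemma 2.1]{DT}.
\end{proof}

Both conditions pass to compact submanifolds and finite \'etale covers.

\subsection*{Example 2.2}
(a) If $X$ is hyperbolic, then $|f'(0)|$ is uniformly bounded \cite{Brody}, so (J) holds.

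(b) If a Hermitian metric $h$ has $\HSC_h\le0$, then $\log|f'|_h^2$ is subharmonic for every disc, so (J) holds. The same applies to a continuous Finsler metric, for which this subharmonicity is the meaning of non-positive holomorphic curvature. Along a Brody curve $F$, the function $\log|F'|_h^2$ is subharmonic and bounded above, hence constant. Since
$$\partial_z\partial_{\bar z}\log|F'|_h^2\ \ge\ -\HSC_h(F')\,|F'|_h^2,$$
the curve avoids every point where $\HSC_h<0$.

(c) Let $\pi:X\to Y$ be a holomorphic map of compact manifolds whose fibers are hyperbolic. If $Y$ satisfies (J), then so does $X$. To see this, write $\hat f=\pi\circ f$. Brody's reparametrization gives a constant $C$ with
\begin{equation}\label{fiber}
|f'(0)|\le C\Big(\rho^{-1}+\sup_{\D_\rho}|\hat f'|\Big),\qquad 0<\rho\le1,
\end{equation}
since otherwise a fiber would contain a Brody curve. Put $M=\int_\T\log^+|\hat f'|^2d\sigma$ and $\rho=1/(2+M)$. Applying (J) on $Y$ after an automorphism of $\D$, we get
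$$\log^+|\hat f'|^2\le\tfrac{1+\rho}{1-\rho}M+C\le M+2+C\qquad\text{on }\D_\rho.$$
By \eqref{fiber}, $\log^+|f'(0)|^2\le M+C'$. This proves (J), because $|\hat f'|\le C|f'|$.\\

The next lemma lets us pass from open sets to single points.

\subsection*{Lemma 2.3}
\textit{If \textup{(J)} holds, then the union of the images of all Brody curves is closed.}

\begin{proof}
Put $c=\frac14e^{-C_0/2}$ and $\rho=8/c$. We claim that a Brody curve with $\sup|F'|=1$ cannot satisfy $|F'|\le c$ on $\{|z|\le e\rho\}$. Given the claim, a limit of such normalized curves is non-constant, and the lemma follows from Arzel\`a--Ascoli.

Suppose the claim fails, and choose $z_1$ with $|F'(z_1)|\ge\frac12$. Then $|z_1|>e\rho$. For $L>1+\log|z_1|$, let $s$ map $\D$ conformally onto the strip $\{\log\rho<\operatorname{Re}\zeta<L\}$, with $e^{s(0)}=z_1$. The Schwarz lemma gives $|s'(0)|\ge1$. The distortion theorem for convex maps then gives $|s'|\ge\frac14$. For $\frac12\le r<1$, the map $\psi_r(z)=e^{s(rz)}$ thus has $|\psi_r'|\ge1/c$, and
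$$\log^+|(F\circ\psi_r)'|^2\le\log|\psi_r'|^2+\log\max(|F'\circ\psi_r|,c)^2.$$
Since $\log|\psi_r'|^2$ is harmonic, (J) yields
$$\log|F'(z_1)|^2\le C_0+\int_\T\log\max(|F'\circ\psi_r|,c)^2d\sigma.$$
The integrand is bounded and non-positive. As $r\to1$, it tends to $\log c^2$ on the arc corresponding to the left edge of the strip. The measure of this arc tends to $1$ as $L\to\infty$. Hence $\frac14\le e^{C_0}c^2=\frac1{16}$, a contradiction.
\end{proof}

\section{Extremal Discs}

This section sets up the method of \cite{OAI1,LSWZ} in the form we need. The use of Forstneri\v c's theorem and of boundary-unitary frames (cf.\ \cite{BR}) follows \cite{LSWZ}.

Let $g$ be a K\"ahler metric on $X$ and $\nu$ a rotation-invariant probability measure on $\D$. Put
$$G(z)=\int_\D\log\max(|z|,|\zeta|)^{-2}\,d\nu(\zeta),\qquad T_\nu(f)=\int_\D G\,f^*g.$$
The function $G$ is non-negative and radially non-increasing, and $|\partial_zG|=\nu(\D_{|z|})/|z|$ almost everywhere. Green's formula reads
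\begin{equation}\label{green}
\int_\D G\,dd^c\psi=\int_\T\psi\,d\sigma-\int_\D\psi\,d\nu.
\end{equation}
Write $f^\rho(z)=f(\rho z)$. We call a disc $f$ of finite area \textit{regular} if $A_g(f)-A_g(f^\rho)=O(1-\rho)$ as $\rho\to1$.

\subsection*{Lemma 3.1}
\textit{Assume \textup{(S)}. Let $J=c_1A_g+c_2T_\nu+\Phi$ with $c_1,c_2>0$. Suppose that $\Phi$ takes values in $(-\infty,\infty]$, is continuous under locally uniform convergence, and satisfies $\Phi(f^\rho)\le\Phi(f)+O(1-\rho)$ for each $f$. Consider $J$ on all discs, or on all discs with a given center. If $\inf J$ is finite and some minimizing sequence has bounded area, then the infimum is attained at a regular disc.}

\begin{proof}
Lemma 2.1 and Fatou's lemma give a minimizer $f$. Since $G$ is radially non-increasing, $T_\nu(f^\rho)\le T_\nu(f)$. The inequality $J(f)\le J(f^\rho)$ therefore gives
\begin{equation}\label{shrink}
c_1\big(A_g(f)-A_g(f^\rho)\big)\le\Phi(f^\rho)-\Phi(f),
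\end{equation}
so $f$ is regular.
\end{proof}

\subsection*{Lemma 3.2}
\textit{Let $f$ be a regular disc.}
\begin{itemize}
\item[(i)] \textit{The map $f$ extends continuously to $\overline\D$, its derivative has $L^2$ boundary values, and
$$\int_\T g(f')\,d\sigma=\lim_{\rho\to1}\frac{A_g(f)-A_g(f^\rho)}{1-\rho^2}.$$}
\item[(ii)] \textit{There is a frame $W_1,\dots,W_n$ of $f^*T^{1,0}X$ that is continuous on $\overline\D$, holomorphic on $\D$, and $g$--unitary on $\T$. Its Gram matrix $H=(g(W_j,W_k))$ satisfies
\begin{equation}\label{det}
dd^c\log\det H=-f^*\Ric_g,\qquad\int\log\det H\,d\nu=\int_\D G\,f^*\Ric_g.
\end{equation}}
\item[(iii)] \textit{Let $V=z^k\sum_jc_jW_j$, with $k\ge1$ and $c_j\in\C$. There is a holomorphic family of discs $f_s$, with $f_0=f$ and $\partial_sf_s|_{s=0}=V$, whose $(k-1)$--jet at $0$ is independent of $s$. At $s=0$,
\begin{align}
\partial_sA_g(f_s)&=\int_\T g(V,zf')\,d\sigma,\label{A1}\\
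\partial_sT_\nu(f_s)&=-\int_\D\partial_zG\;g(V,f')\,d\mu\quad\text{if $\nu$ has bounded density},\label{T1}\\
\partial_s\partial_{\bar s}T_\nu(f_s)&=\int_\T g(V)\,d\sigma-\int g(V)\,d\nu.\label{T2}
\end{align}
If $f_{j,s}$ is the family for $V=z^kW_j$, then at $s=0$,
\begin{equation}\label{A2}
\sum_j\partial_s\partial_{\bar s}A_g(f_{j,s})=kn-\int_\D f^*\Ric_g.
\end{equation}}
\end{itemize}

\begin{proof}
A holomorphic map of sufficiently small area $A$ on a disc of radius $r$ has $|f'|^2\le CA/r^2$ at the center (the standard $\varepsilon$--regularity estimate; see, e.g., \cite[\S2]{LSWZ}). Regularity thus gives $|f'(z)|^2\le C/(1-|z|)$, so $f$ is continuous on $\overline\D$.

By \cite[Theorem 1.2]{For}, the graph of $f$ over $\overline\D$ has a neighborhood in $\C\times X$ that is fiberwise biholomorphic to an open subset of a holomorphic vector bundle over a neighborhood of $\overline\D$. Trivialize the bundle and subtract a polynomial approximation of the section representing $f$. This gives a ball $\mathbf B\subset\C^n$ and a holomorphic map $\Theta:\D_{1+\varepsilon}\times\mathbf B\to X$, with each $\Theta(z,\cdot)$ an open embedding, such that
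$$f(z)=\Theta(z,\xi(z)).$$
Here $\xi:\overline\D\to\mathbf B$ is continuous, and holomorphic on $\D$. We have $|\xi'|\le C(1+|f'|)$, and the circle means of $|\xi'|^2$ are increasing. By regularity, $\xi'$ lies in the Hardy space $H^2$. This proves (i).

Write $\Theta^*g=dd^c\varphi$, and let $P(z)>0$ be the complex Hessian of $\varphi(z,\cdot)$ at $\xi(z)$. Then $P|_\T\in W^{1,2}(\T)$. By the Wiener--Masani theorem \cite{WM}, $P=S^*S$ almost everywhere on $\T$, where $S$ and $S^{-1}$ are bounded holomorphic matrix functions. Let a subscript $h$ denote rotation of the variable by the angle $h$. Both $S_hS^{-1}$ and $SS_h^{-1}$ equal $I$ at the origin, so
\begin{align*}
\int_\T\big(|S_hS^{-1}-I|^2+|SS_h^{-1}-I|^2\big)d\sigma&=\int_\T\tr\big(P_hP^{-1}+PP_h^{-1}-2I\big)d\sigma\\
&\le C\int_\T|P_h-P|^2d\sigma\ \le\ Ch^2.
\end{align*}
Hence $S$ and $S^{-1}$ have derivatives in $H^2$ and are continuous on $\overline\D$. The columns of $S^{-1}$ define the frame $W_j$. The first identity in \eqref{det} is the definition of $\Ric_g$. The second follows from \eqref{green}, since $H=I$ on $\T$.

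For (iii), let $v:\overline\D\to\C^n$ represent $V$, and put
$$f_s=\Theta(z,\xi+sv),\qquad\varphi_s=\varphi(z,\xi+sv).$$
Then $f_s^*g=dd^c\varphi_s$. As $\xi',v'\in H^2$, we may pass to the boundary in Stokes' theorem:
$$A_g(f_s)=\int_\T z\,\partial_z\varphi_s\,d\sigma=\int_\T\bar z\,\partial_{\bar z}\varphi_s\,d\sigma,\qquad T_\nu(f_s)=\int_\T\varphi_s\,d\sigma-\int\varphi_s\,d\nu.$$
If $\nu$ has bounded density, then also $T_\nu(f_s)=-\int\partial_zG\,\partial_{\bar z}\varphi_s\,d\mu$. All these expressions are smooth in $s$. At $s=0$ we have $\partial_s\partial_{\bar z}\varphi_s=g(V,f')$ and $\partial_s\partial_{\bar s}\varphi_s=g(V)$, which gives \eqref{A1}--\eqref{T2}. Finally, since $H=I$ on $\T$, the left side of \eqref{A2} equals
$$\int_\T z\,\partial_z\big(|z|^{2k}\tr H\big)d\sigma=kn+\int_\T z\,\partial_z\log\det H\,d\sigma=kn+\int_\D dd^c\log\det H.\qedhere$$
\end{proof}

The maps $s\mapsto f_s(z)$ have derivatives bounded uniformly in $z\in\overline\D$. We may therefore differentiate integrals of smooth functions of $f_s$ under the integral sign.

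\section{Proof of Theorem 1.1}

Assume (J), and suppose that $K_X$ is not ample. By Lemma 2.1, $K_X$ is nef and $c_1(K_X)^n=0$. Fix a smooth function $\chi\ge0$ on $X$ that is not identically zero. We will find a Brody curve meeting $\operatorname{supp}\chi$. As $\chi$ is arbitrary, Lemma 2.3 then gives a Brody curve through every point, which proves the theorem.

Constants in this section may depend on $X,\omega,\chi$, but not on the parameters $t$ and $d$.

\subsection*{Lemma 4.1}
\textit{There are $a,C_1>0$ such that, for every $t\in(0,1]$, there exist a K\"ahler metric $g$ and a smooth function $w$ with $\min w=0$ for which $\tilde g:=g-dd^cw$ satisfies
\begin{equation}\label{metrics}
\Ric_g\ge-g,\qquad g^n\le C_1t\,\omega^n,\qquad\tilde g\ge C_1^{-1}t\,\omega,\qquad\tilde g^n\ge e^{a-w-\chi}g^n.
\end{equation}}

\begin{proof}
Put $\theta=-\Ric_\omega$ and $\mathcal V(t)=\int_X(\theta+t\omega)^n$. This polynomial has non-negative coefficients and no constant term. By the Aubin--Yau theorem \cite{Aubin,Yau}, we can solve
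$$g=\theta+t\omega+dd^cu>0,\qquad g^n=e^u\omega^n.$$
Then $\Ric_g=-g+t\omega$. As in \cite{DT,WY2}, the bound $dd^cu\ge-C\omega$ gives $\int_X(\sup u-u)\omega^n\le C$. By Jensen's inequality, for each fixed continuous $\psi\ge0$ with $\psi\not\equiv0$,
$$\int_X\psi\,g^n\ge c_\psi e^{\sup u},\qquad c_\psi>0.$$
Taking $\psi=1$ gives $e^{\sup u}\le C\mathcal V(t)\le C_1t$. Taking $\psi=1-e^{-\chi}$ gives a constant $a>0$ with $\int_Xe^{-\chi}g^n\le e^{-2a}\mathcal V(t)$.

Now put $t'=e^{-a/n}t$ and solve
$$\hat g=\theta+t'\omega+dd^cv>0,\qquad\hat g^n=e^{v-\chi}\omega^n=e^{v-u-\chi}g^n.$$
Integrating, we find
$$e^{-a}\mathcal V(t)\le\mathcal V(t')\le e^{\sup(v-u)-2a}\mathcal V(t).$$
Thus $\sup(v-u)\ge a$. Set $w=\sup(v-u)-(v-u)$. Then $\tilde g=\hat g+(t-t')\omega$, and the last two inequalities follow after enlarging $C_1$.
\end{proof}

For these $g$ and $w$, define
$$E(f)=A_g(f)+\int_\D w\circ f\,d\mu,\qquad m(d)=\sup\{|f'(0)|^2:E(f)\le d\}.$$
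The derivative is still measured with $\omega$. The lower bound in the next lemma is a version of the volume estimate in \cite{OAI1,LSWZ,QT,Zhang}.

\subsection*{Lemma 4.2}
\textit{For $0<d\le1$, we have $C^{-1}d\,t^{-1/n}\le m(d)\le C/t$.}

\begin{proof}
Let $0\le\eta\le1$ be a fixed smooth function with compact support in $\D$, equal to $1$ on $\D_{1/2}$. Then
$$C_1^{-1}t\int_{\D_{1/2}}f^*\omega\le\int\eta\,f^*\tilde g=\int\eta\,f^*g-\int(w\circ f)\,dd^c\eta\le CE(f).$$
The upper bound follows from \eqref{areaJ}.

For the lower bound, choose $x$ with $w(x)=0$ and put $N=4(eC_1t)^{1/n}$. Let $T_0$ denote $T_\nu$ for the Dirac mass at $0$. By Lemma 3.1, the functional
$$A_g(f)+T_0(f)-\min\big(N|f'(0)|^2,d\big)$$
has a regular minimizer $f$ among discs centered at $x$. Comparison with the constant disc gives $A_g(f)+T_0(f)\le d$. Since $dd^cw\le g$ and $w(x)=0$, all circle means of $w\circ f$ are at most $T_0(f)$. Hence $E(f)\le d$.

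Suppose that $N|f'(0)|^2<d$. Summing the second variations along $zW_j$, and using \eqref{T2} and \eqref{A2}, we obtain
$$N\sum_j|W_j(0)|^2\le2n+A_g(f)\le3n.$$
On the other hand, \eqref{det} gives $\det H(0)\ge e^{-T_0(f)}\ge e^{-1}$. By the arithmetic--geometric mean inequality and \eqref{metrics},
$$\sum_j|W_j(0)|^2\ge n(eC_1t)^{-1/n}=4n/N.$$
This is a contradiction, so $m(d)\ge d/N$.
\end{proof}

We next show that a disc can be made to spend a fixed proportion of its domain in $\operatorname{supp}\chi$, while its derivative stays nearly maximal.

\subsection*{Lemma 4.3}
\textit{There are constants $b\ge1$ and $\beta,d_*>0$ such that, for $0<d\le d_*$, some disc $f$ satisfies
$$E(f)\le b^2d,\qquad|f'(0)|^2\ge\tfrac14m(d),\qquad\mu\big(f^{-1}(\operatorname{supp}\chi)\big)\ge3\beta.$$}

\begin{proof}
Put $\delta=a/(8n)$. Fix $\nu$ with a smooth positive density on $\overline\D$, concentrated so close to $\T$ that $G(0)=\int\log|z|^{-2}d\nu\le\delta$. Define
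$$D(f)=\delta A_g(f)+T_\nu(f)+\int w\circ f\,d\nu.$$
There is $b\ge1$, depending only on $\delta$ and $\nu$, with $b^{-1}E\le D\le bE$. Let $d_*=\min(1,a/(4b))$. By Lemma 3.1, the functional
$$J(f)=D(f)-2bd\,\min\left(\frac{2|f'(0)|^2}{m(d)},1\right)$$
has a regular minimizer $f$ among all discs. By the definition of $m(d)$, we have $\inf J\le-bd$. Therefore $D(f)\le bd$ and $|f'(0)|^2\ge m(d)/4$, which gives the first two claims.

The variations along $z^2W_j$ fix the $1$--jet at $0$, so they only affect $D$. Summing their second variations gives
\begin{equation}\label{key}
\int|z|^4\sum_j\tilde g(W_j)\,d\nu\ \le\ n+\delta\big(2n+A_g(f)\big).
\end{equation}
By \eqref{metrics},
$$\sum_j\tilde g(W_j)\ge n\big(e^{(a-w-\chi)\circ f}\det H\big)^{1/n},$$
and by \eqref{det}, $\int\log\det H\,d\nu\ge-T_\nu(f)$. Divide \eqref{key} by $n$, take $n$ times the logarithm, and apply Jensen's inequality on the left. This yields
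$$-2n\delta+a-\int(w+\chi)\circ f\,d\nu-T_\nu(f)\ \le\ 2n\delta+\delta A_g(f).$$
Equivalently,
$$\int\chi\circ f\,d\nu\ \ge\ a-4n\delta-D(f)\ \ge\ a/4.$$
The last claim follows, since $\chi$ and the density of $\nu$ are bounded.
\end{proof}

\subsection*{Proof of Theorem 1.1}
Put $r=\sqrt{1-\beta}$, $r'=(1+r)/2$, and $B=b^2(1-r')^{-2}$. We claim that for small $t$ there is $d\in[t^{1/(2n)},t^{1/(4n)}]$ with
\begin{equation}\label{doubling}
m(Bd)\le B^{5n}m(d).
\end{equation}
Let $d_j=B^jt^{1/(2n)}$ and $k=\lfloor\log(1/t)/(4n\log B)\rfloor$, so that $d_k\le t^{1/(4n)}$. If \eqref{doubling} failed for $d_0,\dots,d_{k-1}$, then
$$m(d_k)\ge B^{5nk}m(d_0)\ge B^{-5n}t^{-5/4}m(d_0).$$
This contradicts Lemma 4.2 for small $t$, and proves the claim.

Choose such a $d$, put $R^2=m(d)$, and take $f$ from Lemma 4.3. By Lemma 4.2, $R\to\infty$ as $t\to0$. For $z\in\D_{r'}$, the disc $\zeta\mapsto f(z+(1-r')\zeta)$ has $E\le Bd$. Hence \eqref{doubling} gives
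\begin{equation}\label{lip}
|f'|\le C_2R\qquad\text{on }\D_{r'}.
\end{equation}
Apply the first inequality of \eqref{areaJ} to $f^{r'}$ and use $|f'(0)|\ge R/2$. We get
$$\int_{\D_{r'}}\Big(\log(C_2R)^2-\log^+|f'|^2\Big)d\mu\le C_3.$$
By \eqref{lip}, the integrand is non-negative for large $R$. Fix $\varepsilon>0$ with $2\log(C_2/\varepsilon)>C_3/\beta$. Once $\varepsilon R\ge1$, the set $\{z\in\D_{r'}:|f'|\le\varepsilon R\}$ has measure at most $\beta$. Also $\mu(\D\setminus\D_r)=\beta$. Lemma 4.3 therefore provides a point $z_t\in\D_r$ with
$$f(z_t)\in\operatorname{supp}\chi,\qquad|f'(z_t)|>\varepsilon R.$$
The maps $F_t(\zeta)=f(z_t+\zeta/R)$ satisfy $|F_t'|\le C_2$ on $\{|\zeta|<(r'-r)R\}$, and $|F_t'(0)|>\varepsilon$. As $t\to0$, a subsequence converges to a Brody curve through a point of $\operatorname{supp}\chi$. \hfill$\Box$

\section{Proof of Theorem 1.2}

Part (ii) follows from (i). Indeed, if $K_X$ is semiample and not ample, then it is not big, by Lemma 2.1. The general Iitaka fiber is then a submanifold of positive dimension with torsion canonical bundle, and it inherits (S).

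For (i), we use the Beauville--Bogomolov decomposition \cite{Bea}. A finite \'etale cover of $X$ is a product of a torus and compact Ricci-flat K\"ahler manifolds with holonomy $\mathrm{SU}(k)$, $k\ge2$, or $\mathrm{Sp}(k)$. Each factor inherits (S), and these groups act transitively on the unit sphere. It therefore suffices to derive a contradiction from the following assumptions: $(X,g)$ satisfies (S), is Ricci-flat but not flat, and has holonomy transitive on the unit sphere. We take $\omega=g$, and we give a real tangent vector the norm of its $(1,0)$--part.

The first step is a function of two points that detects directions of zero curvature. The computation is the one behind the coupling of Brownian motions by parallel transport (cf.\ \cite{Kendall}).

\subsection*{Lemma 5.1}
\textit{There are $\ell>0$ and a real function $\Psi\in C^\infty(X\times X)$ with the following property. Let $\gamma:[0,\ell]\to X$ be a unit speed geodesic with $\HSC_g(\gamma'(0))=0$, and let $W_j$ be a parallel unitary frame along $\gamma$. Then
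$$\sum_jdd^c\Psi\big(W_j(0)\oplus W_j(\ell)\big)\ge1.$$}

\begin{proof}
Let $\Delta=\tr\nabla^2$ act on the bundle of homogeneous polynomials of degree $8$ on the real tangent spaces. We use the $L^2$ inner product on unit spheres as fiber metric. The kernel of $\Delta$ consists of the parallel sections. By transitivity of the holonomy, it is spanned by $|v|^8$. Let $\kappa$ be the mean of $\HSC_g^2$ over the unit sphere bundle. Then $\kappa>0$, since $g$ is K\"ahler and not flat. By elliptic theory, there is a section $q$ with
$$(\Delta q)(v)=\big(\kappa-\HSC_g(v)^2\big)|v|^8.$$
Choose a smooth $\Psi_0$ equal to $q_x(\exp_x^{-1}y)$ near the diagonal.

Let $y=\exp_xv$ with $v$ small, let $e$ be a unit vector at $x$, and let $e'$ be its parallel transport to $y$. Put
$$x(s)=\exp_x(se),\qquad y(s)=\exp_y(se'),\qquad v(s)=\exp_{x(s)}^{-1}y(s).$$
The linearization of $v(s)$ in $v$ is the Jacobi field along $x(s)$ with initial value $v$ and initial derivative $0$. Thus, at $s=0$,
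$$\nabla_sv=O(|v|^2),\qquad\nabla_s^2v=-R^g(v,e)e+O(|v|^2).$$
Sum over an orthonormal basis $e$. The curvature terms cancel because $\Ric_g=0$, and so
$$\sum_e\operatorname{Hess}\Psi_0(e\oplus e',e\oplus e')=(\Delta q)(v)+O(|v|^9).$$
For $v=\ell\gamma'(0)$, the right side is $\kappa\ell^8+O(\ell^9)$. Since $X\times X$ is K\"ahler, the left side is $4\sum_jdd^c\Psi_0(W_j(0)\oplus W_j(\ell))$. Fix $\ell$ small and take $\Psi$ to be a large multiple of $\Psi_0$.
\end{proof}

\subsection*{Proof of Theorem 1.2}
Let $R$ be large; constants below are independent of $R$. Let $\nu$ be the normalized restriction of $\mu$ to the annulus $\{e^{-1/R}<|z|<1\}$, and put $\tau=e^{\sqrt{-1}\ell/R}$. Consider
$$J(f)=A_g(f)+R^{1/2}T_\nu(f)-R^{1/4}\int\Psi\big(f(z),f(\tau z)\big)d\nu-R^2\log|f'(0)|^2.$$
Condition (S), with $\varepsilon$ small in terms of $R$, shows that $J-\frac12A_g$ is bounded below. The total variation distance between $\nu$ and its dilate by $\rho$ is at most $CR(1-\rho)$. Lemma 3.1 thus gives a regular minimizer $f$, and \eqref{shrink} reads
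$$A_g(f)-A_g(f^\rho)\le R^2\log\rho^{-2}+CR^{5/4}(1-\rho).$$
Letting $\rho\to1$, and separately taking $\rho=e^{-1/R}$, we obtain
\begin{equation}\label{speed}
\int_\T|f'|^2d\sigma\le(1+o(1))R^2,\qquad\int|f'|^2d\nu\le CR^2.
\end{equation}

\textit{Step 1: the frame is almost unitary on the annulus.} Take $W_j$ and $H$ from Lemma 3.2. Since $g$ is Ricci-flat, $\log\det H$ is harmonic, and it vanishes on $\T$. Hence $\det H=1$ and $\tr H\ge n$. Put
$$L(z)=|z|^4\sum_jdd^c\Psi\big(W_j(z)\oplus\tau^2W_j(\tau z)\big),$$
so that
\begin{equation}\label{Lbound}
|L(z)|\le C\big(\tr H(z)+\tr H(\tau z)\big).
\end{equation}
The second variations along $z^2W_j$ give
\begin{equation}\label{second}
0\le2n+R^{1/2}\Big(n-\int|z|^4\tr H\,d\nu\Big)-R^{1/4}\int L\,d\nu.
\end{equation}
On the annulus, $|z|^4\ge1-4/R$. From \eqref{Lbound} and \eqref{second} we deduce
\begin{equation}\label{Lsmall}
\int(\tr H-n)\,d\nu\le CR^{-1/4},\qquad\int L\,d\nu\le CR^{-1/4}.
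\end{equation}
If $\lambda_j$ are the eigenvalues of $H$, then $\tr H-n=\sum_j(\lambda_j-1-\log\lambda_j)$. For each $\eta>0$ we have $|\lambda-1|\le\eta+C_\eta(\lambda-1-\log\lambda)$. Therefore $\int|H-I|\,d\nu\to0$.

\textit{Step 2: the derivative is almost constant in this frame.} Here we use the first variation, in the spirit of Lempert's stationary discs \cite{Lempert}. Write $f'=R\sum_jp_jW_j$. The vector function $p$ is holomorphic and lies in $H^2$. By \eqref{speed}, $\int_\T|p|^2d\sigma\le1+o(1)$.

Vary $f$ along $V=z\sum_jp_j(0)W_j$. Then $f_s'(0)=(1+s/R)f'(0)$. By \eqref{A1}, at $s=0$,
$$\partial_sA_g(f_s)=R|p(0)|^2,\qquad\partial_s\big(R^2\log|f_s'(0)|^2\big)=R.$$
The function $\partial_zG$ is bounded and supported in the annulus, which has measure $O(1/R)$. By \eqref{T1}, \eqref{speed} and \eqref{Lsmall},
$$|\partial_sT_\nu(f_s)|\le\frac CR\Big(\int\tr H\,d\nu\Big)^{1/2}\Big(\int|f'|^2d\nu\Big)^{1/2}\le C.$$
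The derivative of the $\Psi$--integral is at most $C\int|V|\,d\nu\le C$. So $\partial_sJ(f_s)=0$ gives $|p(0)|^2=1+O(R^{-1/2})$. It follows that
$$\int|p-p(0)|^2d\nu\le\int_\T|p-p(0)|^2d\sigma=\int_\T|p|^2d\sigma-|p(0)|^2\longrightarrow0.$$

\textit{Step 3: rescaled limits are flat and totally geodesic.} Let
$$Q=\{\zeta:-1<\operatorname{Re}\zeta<0,\ |\operatorname{Im}\zeta|<\ell+1\}.$$
For $z_0\in\T$, pull everything back to $Q$ by $z=z_0e^{\zeta/R}$. By Steps 1 and 2, Fubini's theorem and Chebyshev's inequality, there are sets $\Sigma_R\subset\T$ with $\sigma(\Sigma_R)\to1$ such that
$$\sup_{z_0\in\Sigma_R}\int_Q\big(|H-I|+|p-p(0)|^2\big)\longrightarrow0.$$
Take any sequence $R\to\infty$ and any points $z_0\in\Sigma_R$. The maps $F_R(\zeta)=f(z_0e^{\zeta/R})$ satisfy $F_R'=z\sum_jp_jW_j$. As $p$ is holomorphic, $p-p(0)\to0$ locally uniformly on $Q$. Hence $|F_R'|^2\to1$ in $L^1_{\rm loc}(Q)$. By Lemma 2.1, a subsequence converges locally uniformly to a holomorphic map $F:Q\to X$.

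The sections $W_j$ are holomorphic and bounded in $L^2(Q)$. After passing to a further subsequence, they converge locally uniformly to a holomorphic frame of $F^*T^{1,0}X$ that is unitary everywhere. Such a frame is parallel, so $F^*T^{1,0}X$ is flat and $\HSC_g(F')=0$. Moreover, $F'$ is a constant combination of this frame and has unit length. Thus each curve $y\mapsto F(x+\sqrt{-1}y)$ is a unit speed geodesic to which Lemma 5.1 applies.

Since $\tau\to1$ and the sequences were arbitrary, we conclude the following. For each compact $K\subset(-1,0)$ and all large $R$,
$$L(z_0e^{x/R})\ge\tfrac12\qquad\text{for all }z_0\in\Sigma_R,\ x\in K.$$
Hence $\nu\{L<\frac12\}\to0$. By \eqref{Lbound} and $\int|H-I|\,d\nu\to0$, the integral of $|L|$ over $\{L<\frac12\}$ tends to $0$. Therefore $\liminf\int L\,d\nu\ge\frac12$, which contradicts \eqref{Lsmall}. \hfill$\Box$\\

Both proofs rely on the closedness of $g$ in \eqref{T2} and \eqref{A2}. For a Hermitian metric, these formulas acquire terms involving $dg$ and $dd^cg$, which we cannot control on discs with large derivative. The following question therefore remains open. By Example 2.2(b), a positive answer would prove \cite[Conjecture 1.1(b)]{YZ}.

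\subsection*{Question 5.2}
Does Theorem 1.1 hold for every compact complex manifold?

\begin{thebibliography}{99}

\bibitem{Aubin} T. Aubin, \textit{\'Equations du type Monge--Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. 102 (1978).

\bibitem{Bea} A. Beauville, \textit{Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983).

\bibitem{BR} B. Berndtsson and J.-P. Rosay, \textit{Quasi-isometric vector bundles and bounded factorization of holomorphic matrices}, Ann. Inst. Fourier 53 (2003).

\bibitem{BS} K. Broder and J. Stanfield, \textit{A general Schwarz lemma for Hermitian manifolds}, arXiv preprint, September 2023.

\bibitem{Brody} R. Brody, \textit{Compact manifolds and hyperbolicity}, Trans. Amer. Math. Soc. 235 (1978).

\bibitem{CH} J. Cao and A. H\"oring, \textit{Rational curves on compact K\"ahler manifolds}, J. Differential Geom. 114 (2020).

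\bibitem{DP} J.-P. Demailly and M. P\u aun, \textit{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).

\bibitem{DT} S. Diverio and S. Trapani, \textit{Quasi-negative holomorphic sectional curvature and positivity of the canonical bundle}, J. Differential Geom. 111 (2019).

\bibitem{For} F. Forstneri\v c, \textit{Manifolds of holomorphic mappings from strongly pseudoconvex domains}, Asian J. Math. 11 (2007).

\bibitem{Kendall} W. S. Kendall, \textit{Nonnegative Ricci curvature and the Brownian coupling property}, Stochastics 19 (1986).

\bibitem{Lempert} L. Lempert, \textit{La m\'etrique de Kobayashi et la repr\'esentation des domaines sur la boule}, Bull. Soc. Math. France 109 (1981).

\bibitem{LSWZ} Y. Li, H. Sun, Z. Wang and X. Zhou, \textit{Disc functionals and rational curves}, arXiv:2611.30833.

\bibitem{OAI1} OpenAI, \textit{Canonical ampleness of compact hyperbolic K\"ahler manifolds}, preprint, September 2026, github.com/openai/math.

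\bibitem{OAI2} OpenAI, \textit{Log abundance in characteristic zero}, preprint, September 2026, github.com/openai/math.

\bibitem{Ou} W. Ou, \textit{A characterization of uniruled compact K\"ahler manifolds}, arXiv:2501.18088.

\bibitem{QT} X. Qin and Y. Tian, \textit{Brody hyperbolicity, canonical ampleness, and subvarieties of general type}, arXiv:2611.41453.

\bibitem{Tang} K. Tang, \textit{Hermitian manifolds with nonpositive holomorphic sectional curvature}, arXiv:2607.23246.

\bibitem{TY} V. Tosatti and X. Yang, \textit{An extension of a theorem of Wu--Yau}, J. Differential Geom. 107 (2017).

\bibitem{Wan} X. Wan, \textit{Positivity of the canonical bundle and Hermitian metrics with quasi-negative holomorphic sectional curvature}, arXiv:2610.08111.

\bibitem{WM} N. Wiener and P. Masani, \textit{The prediction theory of multivariate stochastic processes, I}, Acta Math. 98 (1957).

\bibitem{WY1} D. Wu and S.-T. Yau, \textit{Negative holomorphic curvature and positive canonical bundle}, Invent. Math. 204 (2016).

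\bibitem{WY2} D. Wu and S.-T. Yau, \textit{A remark on our paper ``Negative holomorphic curvature and positive canonical bundle''}, Comm. Anal. Geom. 24 (2016).

\bibitem{YZ} X. Yang and F. Zheng, \textit{On real bisectional curvature for Hermitian manifolds}, Trans. Amer. Math. Soc. 371 (2019).

\bibitem{Yau} S.-T. Yau, \textit{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).

\bibitem{Zhang} S. Zhang, \textit{Remark on Kobayashi's conjecture: a volume Schwarz lemma}, arXiv:2611.26524.

\bibitem{Str1} \textit{Compact K\"ahler manifolds with semi-negative holomorphic sectional curvature}, arXiv:2612.42717.

\bibitem{Str2} \textit{Compact K\"ahler manifolds with nonpositive holomorphic sectional curvature}, arXiv:2612.42748.

\end{thebibliography}

\end{document}
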